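\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}

\title{Weight absorption on varifolds and design curves of optimal length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed curve on the sphere $\Sp^n$ is a $t$-design if every polynomial of degree at most $t$ has the same average on the curve as on the sphere. Ehler and Gr\"ochenig showed that its length is at least of order $t^{n-1}$ and asked whether this order is attained. The answer was known to be positive for $n=2$ and $n=3$. We prove that it is positive in every dimension, with curves that are smooth and simple, or alternatively piecewise geodesic. More generally, every closed Riemannian $n$-manifold contains, for $1\le d<n$, connected embedded $d$-dimensional designs of any prescribed volume above $Ct^{n-d}$. They have bounded geometry at their natural scale, and they can be made to reproduce moments of the tangent planes as well. The proof views a submanifold as a varifold whose weight is first allowed to change freely, and then absorbs the change of weight into the Jacobian of a diffeomorphism.
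\end{abstract}

\section{Introduction}
Spherical designs were introduced by Delsarte, Goethals and Seidel \cite{DGS} as finite subsets of $\Sp^n$ on which polynomials of degree at most $t$ have the same average as on the whole sphere. They exist for all $n$ and $t$ \cite{SZ}, and they have at least a constant times $t^n$ points. Korevaar and Meyers \cite{KM} conjectured that this order is attained. Their conjecture was proved by Bondarenko, Radchenko and Viazovska \cite{BRV}, who later obtained designs that are also well separated \cite{BRV2}. The result has since been extended to compact algebraic manifolds \cite{EMO} and to closed Riemannian manifolds \cite{GG}, where eigenfunctions of the Laplacian play the role of polynomials.

When a field is measured by a moving sensor, the cost is the length of the trajectory rather than the number of samples \cite{UV}. This led Ehler and Gr\"ochenig \cite{EG} to define a \textit{$t$-design curve} as a closed, piecewise smooth curve $c$ on $\Sp^n$, with finitely many self-intersections, such that
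\begin{equation}\label{eq:design_curve}
\frac{1}{\operatorname{length}(c)}\int_c P\,ds=\int_{\Sp^n}P\,d\sigma\qquad\text{for all polynomials $P$ of degree at most $t$,}
\end{equation}
where $\sigma$ is the uniform probability measure. They proved that the length is at least of order $t^{n-1}$, and posed the analogue of the Korevaar--Meyers problem: \textit{do there exist $t$-design curves on $\Sp^n$ of length $O(t^{n-1})$?} They solved it for $n=2$, and in general dimension they constructed curves of length $O(t^{n(n-1)/2})$. Lindblad \cite{Lindblad1} solved the case $n=3$ by means of the Hopf fibration. He then reached the optimal order for two weaker notions, namely weighted design curves in every dimension and approximate design curves in odd dimensions \cite{Lindblad2}. To the best of our knowledge, the original problem has remained open for every $n\geq4$.

The difficulty is that the measure in \eqref{eq:design_curve} is dictated by the geometry of the curve. With a free weight, exactness is a linear problem. Without one it is nonlinear, and in particular the arcs that one adds to connect a good set of nodes carry mass of their own, which destroys exactness.

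Our way around this comes from the varifold metamorphosis model of Hsieh and Charon \cite{HC}. They let a $d$-dimensional varifold evolve by two separate mechanisms, a diffeomorphism and a reweighting function, and they solve for the weight while the deformation is held fixed. They also point out that for $d\geq1$ the two mechanisms are coupled, since a diffeomorphism changes mass through its Jacobian along the tangent plane. Their explicit geodesics between Dirac $1$-varifolds show a change of mass being shared between the two, and being carried entirely by stretching when reweighting becomes infinitely expensive. We use this exchange as a method of construction. We first solve the design problem with free weights. We then produce these weights by stretching a fixed submanifold inside small boxes. Stretching modifies the linear problem that the weights had to solve, and a fixed point argument makes the two steps consistent.

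The main goal of this paper is to answer the question of Ehler and Gr\"ochenig affirmatively in all dimensions. The method uses no symmetry and gives a good deal more. On any closed Riemannian manifold of dimension $n$, and for any $1\le d<n$, we obtain smooth embedded $d$-dimensional designs whose volume is any prescribed number $V\geq Ct^{n-d}$. Their diffeomorphism type can be that of any closed connected submanifold. Their curvature is at most of order $V^{1/(n-d)}$, and distinct sheets are separated by a distance of order $V^{-1/(n-d)}$. The uniform measure can be replaced by any density bounded above and below, and the test functions may depend polynomially on the tangent plane. The order $t^{n-d}$ is optimal among all curves, and among all submanifolds with mean curvature $O(t)$.

\vskip2ex

\textbf{Relationship to other works.} From \cite{HC} we borrow the point of view described above, but none of its theorems. The passage from an $L^1$ Marcinkiewicz--Zygmund inequality to positive weights by convex duality is due to Mhaskar, Narcowich and Ward \cite{MNW}, and such inequalities on manifolds were developed by Filbir and Mhaskar \cite{FM}. Combining them with a topological argument is the strategy of \cite{BRV,GG}. In those works the unknowns are the positions of points, which have no Jacobian, whereas ours are local amounts of stretching. Increasing length through fine oscillations is a classical device, familiar from the work of Nash \cite{Nash}. Approximate, rather than exact, matching of measures by curves is studied in \cite{EGNS}. Designs made of geodesic arcs were considered by Ehler, Gr\"ochenig and Karner \cite{EGK}, who obtained geodesic cycles of optimal length that satisfy Marcinkiewicz--Zygmund inequalities. Theorem \ref{thm:polygon} below gives such cycles that are exact designs.

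\vskip2ex

\textbf{Structure of the paper.} Section \ref{sec:designs} introduces designs in the language of varifolds and states the main results. Section \ref{sec:relaxed} treats the relaxed problem in which the weights are free. Section \ref{sec:realization} constructs a template submanifold and the deformations that realize the weights. All proofs are collected in the Appendix.

\section{Varifold designs}
\label{sec:designs}
\subsection{Submanifolds, deformations and weights}
Throughout, $(X,g)$ is a smooth closed connected Riemannian manifold of dimension $n\geq2$, $\sigma$ is its volume measure normalized to have mass one, and $1\le d\le n-1$. We write $G^n_d$ for the Grassmannian of unoriented $d$-planes in $\R^n$, and $G_d(X)$ for the bundle of pairs $(x,U)$ where $U$ is a $d$-plane in $T_xX$. The orthogonal projector onto $U$ is denoted by $p_U$ and viewed as a $2$-tensor.

A \textit{varifold} is a finite nonnegative Radon measure $\mu$ on $G_d(X)$, and $(\mu\vert\omega)$ is the integral of a function $\omega$ against it. A compact $d$-dimensional submanifold $\Sigma$, or a simple piecewise smooth curve, defines the varifold
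\[
(\mu_\Sigma\vert\omega)=\int_\Sigma\omega(x,T_x\Sigma)\,d\vol_\Sigma(x).
\]
As in \cite{HC}, there are two ways of transforming a varifold. One can multiply it by a positive function $\alpha$, or push it forward by a diffeomorphism $\varphi$:
\[
(\varphi_\#\mu\vert\omega)=\int\omega(\varphi(x),d_x\varphi\cdot U)\,J_U\varphi(x)\,d\mu(x,U),
\]
where $J_U\varphi$ is the $d$-dimensional Jacobian of $\varphi$ along $U$. Only the second operation preserves the class of submanifolds, since $\varphi_\#\mu_\Sigma=\mu_{\varphi(\Sigma)}$.

The \textit{isotropic varifold} $\bar\nu$ is the probability measure on $G_d(X)$ under which $x$ has law $\sigma$ and $U$ is uniformly distributed in the fibre. For $\kappa\geq1$, we call a probability measure $\nu$ on $G_d(X)$ \textit{$\kappa$-admissible} if $\kappa^{-1}\bar\nu\le\nu\le\kappa\bar\nu$.

\subsection{Band-limited test functions}
Let $\Pi_t$ be the span of the eigenfunctions of the nonnegative Laplacian of $X$ with eigenvalue at most $t^2$. To include a dependence on the tangent plane, fix an integer $r\geq0$ and let $E_x$ be the span of the tensors $p_U^{\otimes r}$, where $U$ ranges over the $d$-planes of $T_xX$. This subspace is invariant under the orthogonal group, so $E$ is a parallel subbundle of $(TX)^{\otimes2r}$. A section $T$ of $E$ defines the function
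\[
\omega_T(x,U)=\langle T(x),p_U^{\otimes r}\rangle ,
\]
and $T(x)$ is determined by $\omega_T(x,\cdot)$. We let $\Pi_{t,r}$ be the finite-dimensional space of the functions $\omega_T$ for which $T$ is a linear combination of eigensections of $\nabla^*\nabla$ with eigenvalue at most $t^2$.

The orthogonal projection of $d^{-r}g^{\otimes r}$ onto $E$ is a parallel section $T_0$ with $\omega_{T_0}=1$. Multiplying it by eigenfunctions shows that $\Pi_t=\Pi_{t,0}\subset\Pi_{t,r}$. In particular $\Pi_{t,r}$ contains the constants.

\begin{definition}
We say that $\Sigma$ is a $(t,r)$-design for $\nu$ if
\[
\frac{1}{\vol(\Sigma)}(\mu_\Sigma\vert\omega)=(\nu\vert\omega)\qquad\text{for all }\omega\in\Pi_{t,r}.
\]
\end{definition}
For $r=0$ and $\nu=\bar\nu$ this is the usual design property. For a curve, the case $r=1$, $\nu=\bar\nu$ asks in addition that the average of $T(\dot c,\dot c)$ with respect to arc length equal $\frac1n\int\operatorname{tr}T\,d\sigma$ for every band-limited symmetric $2$-tensor field $T$.

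\subsection{Designs of optimal volume}
A \textit{chart at scale $\delta$} centred at $x$ is a map $z\mapsto\exp_x(\delta Fz)$, where $F:\R^n\to T_xX$ is a linear isometry. We use it only on balls where it is an embedding. Euclidean balls centred at the origin are written $B_\rho$, or $B^d_\rho$ in $\R^d$.

\begin{definition}
Let $K=(K_0,K_2,K_3,\dots)$ be a sequence of constants with $K_0\geq2$. A submanifold $\Sigma$ is $K$-regular at scale $\delta$ at a point $x\in\Sigma$ if the following holds in some chart at scale $\delta$ centred at $x$. The part of $\Sigma$ in $B^d_{1/K_0}\times B^{n-d}_{1/K_0}$ is the graph of a map $u$ on $B^d_{1/K_0}$ with $Du(0)=0$, $|Du|\le1/2$ and $|D^ju|\le K_j$ for $j\geq2$. We omit the point if this holds for all $x\in\Sigma$.
\end{definition}
Regularity at scale $\delta$ bounds the curvature by a multiple of $1/\delta$ and keeps distinct sheets a multiple of $\delta$ apart. It is preserved when $\delta$ decreases or the constants $K_j$ increase. Our main result is the following.

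\begin{theorem}\label{thm:main}
Let $S\subset X$ be a smooth closed connected submanifold of dimension $d$, and let $r\geq0$ and $\kappa\geq1$. There exist $C$ and $K$ with the following property. For every $\kappa$-admissible $\nu$, every $t\geq1$ and every $V\geq Ct^{n-d}$, there is a smooth embedded submanifold $\Sigma\subset X$, diffeomorphic to $S$, such that:
\begin{enumerate}
\item $\vol(\Sigma)=V$;
\item $\Sigma$ is a $(t,r)$-design for $\nu$;
\item $\Sigma$ is $K$-regular at scale $V^{-1/(n-d)}$.
\end{enumerate}
\end{theorem}

On $\Sp^n$, polynomials of degree at most $t$ are sums of eigenfunctions with eigenvalue at most $t(t+n-1)\le nt^2$. Taking for $S$ a great circle and replacing $t$ by $\sqrt n\,t$ gives the answer to the problem of \cite{EG}.

\begin{corollary}\label{cor:sphere}
For every $n\geq2$ there is a constant $C_n$ such that, for all integers $t\geq1$ and all $L\geq C_nt^{n-1}$, the sphere $\Sp^n$ contains a smooth simple closed $t$-design curve of length exactly $L$ and curvature at most $C_nL^{1/(n-1)}$.
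\end{corollary}

The curves can also be made of geodesic segments.

\begin{theorem}\label{thm:polygon}
Let $d=1$, $r\geq0$ and $\kappa\geq1$. There exists $C$ such that, for every $\kappa$-admissible $\nu$, every $t\geq1$ and every $L\geq Ct^{n-1}$, there is a simple closed geodesic polygon in $X$ of length $L$, with at most $CL^{n/(n-1)}$ edges, which is a $(t,r)$-design for $\nu$.
\end{theorem}

The exponents cannot be improved. The first part of the next statement extends the lower bound of \cite{EG} from spheres to general manifolds.

\begin{theorem}\label{thm:lower}
Let $\kappa\geq1$ and $H_0\geq0$. There exist $t_0$ and $c_0>0$ such that the following holds for all $t\geq t_0$ and all $\kappa$-admissible $\nu$.
\begin{enumerate}
\item A closed piecewise smooth curve that is a $(t,0)$-design for $\nu$ has length at least $c_0t^{n-1}$.
\item A smooth closed $d$-dimensional submanifold with mean curvature at most $H_0t$ that is a $(t,0)$-design for $\nu$ has volume at least $c_0t^{n-d}$.
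\end{enumerate}
\end{theorem}
For $V=Ct^{n-d}$, the submanifolds of Theorem \ref{thm:main} have mean curvature $O(t)$, so they attain this bound up to a constant factor. Theorems \ref{thm:main} and \ref{thm:polygon} are proved in Appendix \ref{app:main}, using the next two sections. Theorem \ref{thm:lower} is proved in Appendix \ref{app:lower}.

\section{Relaxed design problem}
\label{sec:relaxed}
We first replace the submanifold by a finite sum of Dirac varifolds with free weights. For the later steps it is not enough to find one set of exact weights. We need to be able to correct any sufficiently small error, by weights that depend continuously on that error.

\subsection{Discretization of the target}
A \textit{$\delta$-net} is a finite family of points $x_i$, at mutual distances at least $4\delta$, such that every point of $X$ is within $6\delta$ of one of them. Its Voronoi cells $Q_i$, with ties broken arbitrarily, form a Borel partition of $X$ with
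\[
B(x_i,2\delta)\subset Q_i\subset\bar B(x_i,6\delta).
\]
For small $\delta$, the measure $\sigma(Q_i)$ is comparable to $\delta^n$. We fix a chart $\Phi_i$ at scale $\delta$ centred at each $x_i$, which identifies $T_{x_i}X$ with $\R^n$. We denote by $\tau_i$ the parallel transport to $x_i$ along radial geodesics.

Given $\eta>0$, choose planes $U_1,\dots,U_J\in G^n_d$ and a partition of $G^n_d$ into Borel sets $R_1,\dots,R_J$ of positive measure, such that $|p_U-p_{U_j}|\le\eta$ for $U\in R_j$. Let $I$ be the set of pairs $a=(i,j)$. For a target $\nu$ and a volume $V>0$, set
\begin{equation}\label{eq:cells}
\xi_a=(x_i,U_j),\qquad\Omega_a=\{(x,U):x\in Q_i,\ \tau_iU\in R_j\},\qquad b_a=V\nu(\Omega_a).
\end{equation}
The discrete varifold $\sum_ab_a\delta_{\xi_a}$ approximates $V\nu$. For $\omega=\omega_T\in\Pi_{t,r}$ we write
\[
\|\omega\|_b=\sum_{a\in I}b_a|\omega(\xi_a)|,\qquad\Theta_i(\omega)=\sup_{B(x_i,7\delta)}\big(|T|+t^{-1}|\nabla T|\big).
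\]
Integrating $\nabla T$ along the radial geodesic gives, for $x\in B(x_i,7\delta)$,
\begin{equation}\label{eq:pointwise}
|\omega(x,U)|\le C\,\Theta_i(\omega),\qquad|\omega(x,U)-\omega(\xi_{(i,j)})|\le C\big(\delta t+|p_{\tau_iU}-p_{U_j}|\big)\Theta_i(\omega),
\end{equation}
where $C$ depends only on $d$ and $r$. The following Marcinkiewicz--Zygmund estimate is proved in Appendix \ref{app:MZ}.

\begin{proposition}\label{prop:MZ}
There exist $\eta,\varepsilon_0>0$ and $C_0$, depending only on $X,d,r$ and $\kappa$, such that the following holds. If $t\geq1$, $\delta t\le\varepsilon_0$ and $\nu$ is $\kappa$-admissible, then for every $\delta$-net and all $\omega\in\Pi_{t,r}$,
\begin{align}
\delta^n\sum_i\Theta_i(\omega)&\le\frac{C_0}{V}\,\|\omega\|_b,\label{eq:MZ1}\\
\Big|V(\nu\vert\omega)-\sum_ab_a\omega(\xi_a)\Big|&\le\frac18\,\|\omega\|_b.\label{eq:MZ2}
\end{align}
\end{proposition}
From now on $\eta$, the planes $U_j$ and the sets $R_j$ are fixed accordingly. They do not depend on $t$, $\delta$ or $V$.

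\subsection{Weight change at fixed geometry}
Let $\mathcal Z$ be the set of linear forms $e$ on $\Pi_{t,r}$ such that $|e(\omega)|\le\frac12\|\omega\|_b$ for all $\omega$. These are the errors that we can correct by reweighting.

\begin{lemma}\label{lemma:weights}
There is a continuous map $\alpha:\mathcal Z\to[\frac12,\frac32]^I$ such that
\[
\sum_a\big(\alpha_a(e)-1\big)b_a\,\omega(\xi_a)=e(\omega)\qquad\text{for all }e\in\mathcal Z,\ \omega\in\Pi_{t,r}.
\]
\end{lemma}
Together with \eqref{eq:MZ2}, this already provides a weighted discrete design. The next statement says that the weights can be replaced by any mechanism that varies the mass near each $\xi_a$ over a wide enough range.

\begin{proposition}\label{prop:absorption}
For $s\in[0,1]^I$, let $\mu_s$ be a varifold and let $m_a(s)$, $a\in I$, be real numbers, all depending continuously on $s$ (weakly in the case of $\mu_s$). Assume that \eqref{eq:MZ2} holds, that
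\begin{equation}\label{eq:faces}
m_a(s)\le\tfrac12b_a\ \text{ when }s_a=0,\qquad m_a(s)\geq\tfrac32b_a\ \text{ when }s_a=1,
\end{equation}
and that for all $s$ and all $\omega\in\Pi_{t,r}$,
\begin{equation}\label{eq:close}
\Big|(\mu_s\vert\omega)-\sum_am_a(s)\,\omega(\xi_a)\Big|\le\frac38\,\|\omega\|_b.
\end{equation}
Then there exists $s$ such that $(\mu_s\vert\omega)=V(\nu\vert\omega)$ for all $\omega\in\Pi_{t,r}$.
\end{proposition}
The proofs of Lemma \ref{lemma:weights} and Proposition \ref{prop:absorption} are in Appendix \ref{app:absorption}. No monotonicity or differentiability in $s$ is required.

\section{Realization of the weights by deformations}
\label{sec:realization}
We now construct a family $\mu_s=(\varphi_s)_\#\mu_{\Sigma_0}$ to which Proposition \ref{prop:absorption} applies.

\subsection{A connected template}
\label{ssec:template}
Let $e_1,\dots,e_n$ be the standard basis of $\R^n$. For each $j$, choose $O_j\in O(n)$ with
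\[
U_j=O_j\operatorname{span}(e_2,\dots,e_{d+1}).
\]
We fix a \textit{model sphere}. This is a smooth embedded $d$-sphere $\Sigma_*\subset B_1\subset\R^n$, not contained in $B_{3/4}$, together with disjoint boxes $\mathcal B_j=z_j+O_j[-\ell,\ell]^n\subset B_{1/2}$ such that
\begin{equation}\label{eq:model}
\Sigma_*\cap\mathcal B_j=z_j+O_j\big([-\ell,\ell]^d\times\{0\}\big),\qquad j=1,\dots,J.
\end{equation}
To obtain one, take distinct points $z_j\in B_{1/2}$ and disjoint small spheres through them, which are flat near $z_j$ with tangent plane $O_j(\R^d\times\{0\})$. Add one more sphere outside $\bar B_{3/4}$. Join all of them by connected sums away from the points $z_j$, and take $\ell$ small.

The template is made of a copy of $\Sigma_*$ at each point of a net, joined to one another and to $S$. What needs care is that the joining must not degrade the regularity as $\delta\to0$.

\begin{proposition}\label{prop:template}
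There exist $\delta_0>0$ and $K$ such that, for every $\delta\le\delta_0$, one can find a $\delta$-net $(x_i)$, charts $\Phi_i$, and a smooth embedded submanifold $\Sigma_0$ with the following properties. It is diffeomorphic to $S$, it is $K$-regular at scale $\delta$, and it coincides with $\Phi_i(\Sigma_*)$ in each ball $\bar B(x_i,\delta/2)$.
\end{proposition}
The proof is given in Appendix \ref{app:template}. Regularity implies in particular that $\vol(\Sigma_0\cap Q_i)\le C\delta^d$.

\subsection{Corrugations}
In the box $\mathcal B_j$ we use the coordinates $(y,w)\in[-\ell,\ell]^d\times[-\ell,\ell]^{n-d}$ given by $z_j+O_j(y,w)$. Fix a nonzero function $\zeta\in C_c^\infty((-\ell,\ell)^d)$ with $0\le\zeta\le1$, and a function $\psi\in C_c^\infty((-\ell,\ell)^{n-d})$ equal to $1$ on $[-\ell/2,\ell/2]^{n-d}$. For a frequency $M\geq1$, let
\[
\phi_M(y)=\frac\ell2\,\zeta(y)\sin(My_1).
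\]
The flow at time $s_a\in[0,1]$ of the vector field $\phi_M(y)\psi(w)\,\partial_{w_1}$ is supported in the box. It maps the flat piece \eqref{eq:model} onto the graph
\[
w=(s_a\phi_M(y),0,\dots,0).
\]
For $s\in[0,1]^I$, let $\varphi_s$ be the diffeomorphism of $X$ that is given by this flow in each box $\Phi_i(\mathcal B_j)$, $a=(i,j)$, and is the identity elsewhere. We set
\[
\Sigma_s=\varphi_s(\Sigma_0),\qquad m_a(s)=\vol\big(\Sigma_s\cap\Phi_i(\mathcal B_j)\big).
\]
For large $M$, a deep corrugation has a large volume, and most of that volume is nearly parallel to $U_j$. It therefore behaves like a Dirac varifold at $\xi_a$ with adjustable weight.

\begin{proposition}\label{prop:corrugation}
There exist $M_0$ and $C_1$, independent of $M$, $s$, $t$ and $\delta$, such that the following holds for $M\geq M_0$, $t\geq1$ and $\delta\le\delta_0$. We have
\begin{equation}\label{eq:masses}
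m_a(s)\le C_1\delta^d\ \text{ when }s_a=0,\qquad m_a(s)\geq C_1^{-1}M\delta^d\ \text{ when }s_a=1,
\end{equation}
and for all $s\in[0,1]^I$ and $\omega\in\Pi_{t,r}$,
\begin{equation}\label{eq:corr_error}
\Big|(\mu_{\Sigma_s}\vert\omega)-\sum_am_a(s)\,\omega(\xi_a)\Big|\le C_1(1+M\delta t)\,\delta^d\sum_i\Theta_i(\omega).
\end{equation}
Moreover, for each $M$ there is a sequence $K$ such that all the submanifolds $\Sigma_s$ are $K$-regular at scale $\delta$.
\end{proposition}
The proof is in Appendix \ref{app:corrugation}.

\begin{remark}
The mass available in \eqref{eq:masses} grows linearly with $M$, whereas the error in \eqref{eq:corr_error} stays bounded as long as $M\delta t\le1$. This error includes all the tubes that make the template connected. They can thus be reduced to a small fraction of the total volume, and their effect is cancelled exactly by the choice of $s$.
\end{remark}

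\section{Conclusion}
We have shown that $t$-design curves of length $O(t^{n-1})$ exist on spheres of every dimension. The same holds on all closed Riemannian manifolds, and submanifolds of every positive dimension attain the corresponding optimal volume. The proof separates the weight of a varifold from its geometry, solves for the weight by linear methods, and then returns the weight to the geometry through a Jacobian.

The method has limitations. It does not determine the best constant in Corollary \ref{cor:sphere}, even on $\Sp^2$, and the fixed point argument gives no formula for the curves. It says nothing about point designs, for which there is no Jacobian to exploit. We have also used unoriented planes only. Oriented moments of a closed submanifold are constrained by Stokes' theorem, and matching them would require other deformations.

Finally, our curves of optimal length have curvature of order $t$. For mobile sampling it would be useful to know how small the curvature can be made at this length.

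\begin{appendices}
\section{Proof of Proposition \ref{prop:MZ}}
\label{app:MZ}
In this section, constants depend only on $X,d,r$ and $\kappa$. We take $\varepsilon_0\le1$ so small that $7\varepsilon_0$ is less than the injectivity radius of $X$.

Let $\mathcal L=\nabla^*\nabla$ act on sections of $E$. Let $\chi\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$, and let $k_t(x,y)$ be the kernel of $\chi(\sqrt{\mathcal L}/t)$ with respect to $\sigma$. For $t\geq1$ we have
\begin{equation}\label{eq:kernel}
|k_t(x,y)|+t^{-1}|\nabla_xk_t(x,y)|\le Ct^n\big(1+t\dist(x,y)\big)^{-n-1}.
\end{equation}
This is a standard consequence of the method of \cite{CGT}, which we recall. For an integer $q\geq0$, put $\chi_q(u)=u^{2q}\chi(u)$. Then
\[
(\mathcal L/t^2)^q\chi(\sqrt{\mathcal L}/t)=\frac1{2\pi}\int_\R\widehat{\chi_q}(v)\cos\big(v\sqrt{\mathcal L}/t\big)\,dv .
\]
The operator $\cos(v\sqrt{\mathcal L})$ is a contraction of $L^2$, and by finite propagation speed it enlarges supports by at most $|v|$. Let $D_x=B(x,r_0/t)$, where $r_0\le1$ is less than the injectivity radius. The norm of the above operator from $L^2(D_y)$ to $L^2(D_x)$ is at most
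\[
\int_{|v|\geq t\dist(x,y)-2}|\widehat{\chi_q}(v)|\,dv\le C_q\big(1+t\dist(x,y)\big)^{-n-1}.
\]
Interior elliptic estimates and the Sobolev embedding, applied at scale $1/t$, give for every smooth section $u$
\[
|u(x)|+t^{-1}|\nabla u(x)|\le Ct^{n/2}\sum_{q=0}^n\|(\mathcal L/t^2)^qu\|_{L^2(D_x)}.
\]
Applying this in the variable $x$, and then by duality in the variable $y$, proves \eqref{eq:kernel}.

Now let $\omega=\omega_T\in\Pi_{t,r}$, so that $T=\chi(\sqrt{\mathcal L}/t)T$. Any $x\in Q_i$ is within $13\delta\le13/t$ of all the points of $B(x_i,7\delta)$. Hence \eqref{eq:kernel} yields
\[
\Theta_i(\omega)\le Ct^n\int_X\big(1+t\dist(x,y)\big)^{-n-1}|T(y)|\,d\sigma(y)\qquad\text{for all }x\in Q_i.
\]
We integrate over $x\in Q_i$ and sum over $i$. This gives
\begin{equation}\label{eq:sumTheta}
\sum_i\sigma(Q_i)\Theta_i(\omega)\le C\int_X|T|\,d\sigma\le C\int|\omega|\,d\nu .
\end{equation}
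For the last inequality, observe that $|T(x)|$ and the average of $|\omega_T(x,\cdot)|$ over the fibre are two $O(n)$-invariant norms on the finite-dimensional space $E_x$, and that $\bar\nu\le\kappa\nu$.

By \eqref{eq:pointwise}, \eqref{eq:sumTheta} and $\nu\le\kappa\bar\nu$,
\[
\mathcal E:=\sum_a\int_{\Omega_a}|\omega-\omega(\xi_a)|\,d\nu\le C(\delta t+\eta)\int|\omega|\,d\nu .
\]
Choose $\eta$ and $\varepsilon_0$ so that $C(\varepsilon_0+\eta)\le1/9$. Then
\[
V^{-1}\|\omega\|_b\geq\int|\omega|\,d\nu-\mathcal E\geq\frac89\int|\omega|\,d\nu .
\]
Together with \eqref{eq:sumTheta} and the lower bound on $\sigma(Q_i)$, this proves \eqref{eq:MZ1}. The left side of \eqref{eq:MZ2} is at most $V\mathcal E\le\frac V9\int|\omega|\,d\nu\le\frac18\|\omega\|_b$. \qed

\section{Proof of Proposition \ref{prop:absorption}}
\label{app:absorption}
\textbf{Proof of Lemma \ref{lemma:weights}.} Consider the affine map that sends $\alpha\in[\frac12,\frac32]^I$ to the linear form $\omega\mapsto\sum_a(\alpha_a-1)b_a\omega(\xi_a)$. Its image is a compact convex polytope with support function $\omega\mapsto\frac12\|\omega\|_b$. A compact convex set is determined by its support function, so this polytope is $\mathcal Z$. Triangulate $\mathcal Z$, choose a preimage in the cube for each vertex of the triangulation, and extend affinely on each simplex. Since the cube is convex, this defines a continuous right inverse. \qed

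\vskip1ex
\noindent\textbf{Proof of the Proposition.} For $s\in[0,1]^I$, define a linear form on $\Pi_{t,r}$ by
\[
e_s(\omega)=\Big[V(\nu\vert\omega)-\sum_ab_a\omega(\xi_a)\Big]-\Big[(\mu_s\vert\omega)-\sum_am_a(s)\omega(\xi_a)\Big].
\]
It depends continuously on $s$, and it belongs to $\mathcal Z$ by \eqref{eq:MZ2} and \eqref{eq:close}. The functions
\[
F_a(s)=m_a(s)-\alpha_a(e_s)\,b_a
\]
are therefore continuous. By \eqref{eq:faces}, $F_a\le0$ on the face $s_a=0$ and $F_a\geq0$ on the face $s_a=1$.

By Brouwer's theorem, the map that sends $s$ to the nearest point of the cube to $s-F(s)$ has a fixed point $s$. If $F_a(s)>0$, this forces $s_a=0$, and if $F_a(s)<0$, it forces $s_a=1$. Both are excluded by the signs on the faces. Hence $F(s)=0$, and Lemma \ref{lemma:weights} gives
\[
\sum_a\big(m_a(s)-b_a\big)\omega(\xi_a)=e_s(\omega)\qquad\text{for all }\omega\in\Pi_{t,r}.
\]
Comparing with the definition of $e_s$, we obtain $V(\nu\vert\omega)=(\mu_s\vert\omega)$. \qed

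\section{Proof of Proposition \ref{prop:template}}
\label{app:template}
Let $R=13$. We take $\delta_0$ so small that $5R\delta_0$ is less than the injectivity radius of $X$ and than the normal injectivity radius of $S$. Regularity always refers to the scale $\delta\le\delta_0$. Regularity at a point $x$ depends only on the submanifold in $B(x,\delta)$.

\vskip1ex
\noindent\textbf{The disconnected configuration.} Let $(x_i)$ be a maximal $4\delta$-separated subset of $\{x:\dist(x,S)\geq2\delta\}$. Every point of $X$ is within $2\delta$ of the latter set, so $(x_i)$ is a $\delta$-net. Choose the charts $\Phi_i$ arbitrarily. The submanifold $S$ and the spheres $\Phi_i(\Sigma_*)\subset B(x_i,\delta)$ are at mutual distances at least $\delta$. Their union is therefore regular, with constants independent of $\delta$. We shall connect it without touching the first of the two sets
\[
Z=\bigcup_l\bar B(x_l,\delta/2),\qquad Z^+=\bigcup_lB(x_l,3\delta/4).
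\]

We recall the embedded connected sum. Let $\beta$ be an embedded arc that meets a submanifold $\Sigma$ only at its two endpoints, and is not tangent to $\Sigma$ there. It can be thickened to an embedded copy of $[0,1]\times\bar B^d_1$ that meets $\Sigma$ exactly in $\{0,1\}\times\bar B^d_1$. One removes these two discs, adds $[0,1]\times\partial B^d_1$, and smooths the corners. This can be done in any neighbourhood of $\beta$. If the endpoints lie in different components, these are replaced by their connected sum. The connected sum of a manifold with a standard sphere is diffeomorphic to that manifold \cite{Kosinski}.

\vskip1ex
\noindent\textbf{One step.} We claim that for every $K$ there is $K'\geq K$, independent of $\delta$ and $i$, with the following property. \textit{Let $\Sigma$ be a closed submanifold that is $K$-regular at all its points in $B(x_i,4R\delta)$. Suppose that two points $y,y'$ of $\Sigma\cap\bar B(x_i,R\delta)\setminus Z^+$ lie in different components of $\Sigma$. Then two distinct components meeting $B(x_i,2R\delta)$ can be replaced by their connected sum, through a modification supported in $B(x_i,2R\delta)\setminus Z$, so that the result is $K'$-regular at all its points in $B(x_i,4R\delta)$.}

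Only points of $B(x_i,3R\delta)$ need to be checked. Read the data in the chart $\Phi_i$. They consist of the metric $\delta^{-2}g$ and the submanifold on $B_{4R}$, the boundedly many net points in $\bar B_{3R}$, and the points $y,y'$. By the Arzel\`a--Ascoli theorem, these configurations form a precompact set, for smooth convergence on compact subsets with multiplicity one for the submanifolds.

Fix a reference configuration in the closure of this set. Its marked points $y,y'$ are distinct, because regularity keeps different components a definite distance apart. They can be joined in $B_{2R}\setminus Z$: follow the segment between them and go around the disjoint balls of $Z$. By general position, we can choose an embedded arc from $y$ to $y'$ in $B_{2R}\setminus Z$ that meets the submanifold at finitely many points and is not tangent to it there. These points cut the arc into finitely many subarcs. For each subarc, fix one modification as above, with compact support in $B_{2R}\setminus Z$.

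Now take an actual configuration that is close enough to the reference one. On $B_{3R+2}$, its submanifold is a small normal graph over the reference submanifold. It is thus the image of the latter under a diffeomorphism $\Psi$ that is $C^1$-close to the identity. The higher derivatives of $\Psi$ are bounded in terms of $K$ and the reference configuration. The points $\Psi(y)$ and $\Psi(y')$ lie on the same components as the two actual marked points, hence on different components of $\Sigma$. Consequently, the image of at least one subarc has its endpoints on different components of $\Sigma$. Transport the corresponding modification by $\Psi$. Its support still lies in $B_{2R}\setminus Z$, and the result is regular with constants that depend only on $K$ and the reference configuration. Finitely many such neighbourhoods cover the closure of the set of configurations, which proves the claim.

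\vskip1ex
\noindent\textbf{Iteration.} To \textit{process} an index $i$ means to apply the claim as long as $\bar B(x_i,R\delta)\setminus Z^+$ meets two different components. The number of components meeting $B(x_i,2R\delta)$ is bounded in terms of the initial regularity constants, and it decreases at each step. Processing $i$ therefore takes a bounded number of steps. The final regularity constants depend only on the initial ones in $B(x_i,4R\delta)$.

The number of net points within $8R\delta$ of a given one is bounded. We can thus colour the indices with a bounded number of colours, so that the balls $B(x_i,4R\delta)$ of a given colour are disjoint. We process all the indices, one colour after another. Processing one index does not affect the regularity in the other balls of the same colour. Hence the constants deteriorate only a bounded number of times, and the final submanifold $\Sigma_0$ is $K$-regular with $K$ independent of $\delta$. It is unchanged in $Z$.

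It remains to check that $\Sigma_0$ is connected. At every stage, the set $\Phi_l(\Sigma_*)\cap Z$ lies in a single component $\mathcal C_l$, because components only merge. This component is not contained in $B(x_l,3\delta/4)$. Indeed, either it is the original sphere, or it contains a point of $S$, or it meets another ball of $Z$. So $\mathcal C_l$ contains a point at distance exactly $3\delta/4$ from $x_l$, and this point is outside $Z^+$. Once $i$ has been processed, we therefore have $\mathcal C_l=\mathcal C_i$ whenever $\dist(x_i,x_l)\le12\delta$. The closed balls $\bar B(x_i,6\delta)$ cover the connected manifold $X$, so in the end all the $\mathcal C_l$ coincide.

Finally, $S$ is disjoint from $Z^+$ and meets some ball $\bar B(x_i,6\delta)$. If it was still a separate component when that index was processed, it was merged at that time. Thus $\Sigma_0$ is connected. It is a connected sum of $S$ with standard spheres, and so it is diffeomorphic to $S$. \qed

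\section{Proof of Proposition \ref{prop:corrugation}}
\label{app:corrugation}
In this section, constants are independent of $M$, $s$, $t$ and $\delta$ unless stated otherwise.

We first compute in the Euclidean metric of the box $\mathcal B_j$. We have
\[
\nabla\phi_M=\frac\ell2M\zeta\cos(My_1)\,e_1+O(1),
\]
and the volume element of the graph of $s_a\phi_M$ is $W\,dy$, with $W=(1+s_a^2|\nabla\phi_M|^2)^{1/2}$. The volume of the graph is therefore at most $CM$ for every $s_a$, and it equals $(2\ell)^d$ for $s_a=0$. For $s_a=1$ it is at least
\[
\frac\ell2M\int\zeta\cos^2(My_1)\,dy-C .
\]
The integral tends to $\frac12\int\zeta>0$ as $M\to\infty$, so this is at least $M/C$ for $M\geq M_0$.

The graph is a hypersurface of the $(d+1)$-plane with coordinates $(y,w_1)$, with unit normal $N=(-s_a\nabla\phi_M,1)/W$. The plane $U_j$ is the hyperplane with normal $e_1$ in the same $(d+1)$-plane. The tangent plane $\hat U$ of the graph thus satisfies
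\[
|p_{\hat U}-p_{U_j}|^2=2(1-N_1^2)=\frac{2}{W^2}\Big(1+s_a^2\sum_{k=2}^d(\partial_k\phi_M)^2\Big)\le\frac{C}{W^2},
\]
since the derivatives $\partial_k\phi_M$ with $k\geq2$ are bounded uniformly in $M$. It follows that
\begin{equation}\label{eq:tilt}
\int|p_{\hat U}-p_{U_j}|\,W\,dy\le C .
\end{equation}

We now return to $X$. On the unit ball of the chart $\Phi_i$, the metric $\delta^{-2}g$ is uniformly equivalent to the Euclidean one and differs from it by $O(\delta^2)$. Radial parallel transport differs from the coordinate identification of tangent spaces by $O(\delta^2)$. This gives \eqref{eq:masses} and the bound $m_a(s)\le CM\delta^d$. With \eqref{eq:tilt}, it also gives
\[
\int_{\Sigma_s\cap\Phi_i(\mathcal B_j)}|p_{\tau_iT_x\Sigma_s}-p_{U_j}|\,d\vol(x)\le C(1+M\delta^2)\,\delta^d .
\]
Since $\delta^2\le C\delta t$, the second inequality in \eqref{eq:pointwise} yields
\[
\Big|\int_{\Sigma_s\cap\Phi_i(\mathcal B_j)}\omega(x,T_x\Sigma_s)\,d\vol(x)-m_a(s)\,\omega(\xi_a)\Big|\le C(1+M\delta t)\,\delta^d\,\Theta_i(\omega).
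\]
Outside the boxes, $\Sigma_s$ coincides with $\Sigma_0$, whose volume in $Q_i$ is at most $C\delta^d$. By the first inequality in \eqref{eq:pointwise}, this part contributes at most $C\delta^d\Theta_i(\omega)$ in each cell. Summing over $i$ and over the $J$ boxes of each cell proves \eqref{eq:corr_error}.

For fixed $M$, the maps $\varphi_s^{\pm1}$ have derivatives of every order bounded uniformly in $s$ and $\delta$, when read in the charts $\Phi_i$, and they are the identity outside the boxes. The last assertion therefore follows from the regularity of $\Sigma_0$. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:polygon}}
\label{app:main}
\textbf{Proof of Theorem \ref{thm:main}.} The constants $\eta,\varepsilon_0,C_0$ come from Proposition \ref{prop:MZ}. They determine the model sphere, then $\delta_0$ through Proposition \ref{prop:template}, and then $M_0$ and $C_1$ through Proposition \ref{prop:corrugation}. Since $\nu$ is $\kappa$-admissible and the sets $R_j$ have positive measure, there is a constant $C_2$ such that
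\begin{equation}\label{eq:ba}
C_2^{-1}V\delta^n\le b_a\le C_2V\delta^n\qquad\text{for all }a\in I.
\end{equation}
We define, in this order,
\[
\Lambda=\max\{1,\,2C_1C_2,\,16C_0C_1\},\qquad M=\max\{1,\,M_0,\,\tfrac32C_1C_2\Lambda\},\qquad\varepsilon=\min\{\varepsilon_0,\,\delta_0,\,1/M\},
\]
and $C=\Lambda\varepsilon^{d-n}$. None of these depends on $\nu$, $t$ or $V$.

Given $t\geq1$ and $V\geq Ct^{n-d}$, define $\delta$ by
\[
V=\Lambda\,\delta^{d-n}.
\]
Then $\delta\le\delta t\le\varepsilon$. Take the net, the charts and the template of Proposition \ref{prop:template}, the data \eqref{eq:cells} attached to this net, and the submanifolds $\Sigma_s$. The varifolds $\mu_{\Sigma_s}$ and the masses $m_a(s)$ depend continuously on $s$.

By \eqref{eq:masses} and \eqref{eq:ba}, with $V\delta^n=\Lambda\delta^d$,
\[
m_a(s)\le\frac{C_1C_2}{\Lambda}\,b_a\le\frac12b_a\ \text{ if }s_a=0,\qquad m_a(s)\geq\frac{M}{C_1C_2\Lambda}\,b_a\geq\frac32b_a\ \text{ if }s_a=1.
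\]
This is \eqref{eq:faces}. By \eqref{eq:corr_error}, \eqref{eq:MZ1} and $M\delta t\le1$,
\begin{equation}\label{eq:eighth}
\Big|(\mu_{\Sigma_s}\vert\omega)-\sum_am_a(s)\omega(\xi_a)\Big|\le2C_1\delta^{d-n}\,\frac{C_0}{V}\,\|\omega\|_b=\frac{2C_0C_1}{\Lambda}\,\|\omega\|_b\le\frac18\|\omega\|_b .
\end{equation}
This implies \eqref{eq:close}. Proposition \ref{prop:absorption} now provides $s$ with $(\mu_{\Sigma_s}\vert\omega)=V(\nu\vert\omega)$ for all $\omega\in\Pi_{t,r}$. Taking $\omega=1$ gives $\vol(\Sigma_s)=V$, so $\Sigma_s$ is a $(t,r)$-design for $\nu$. It is embedded and diffeomorphic to $S$. It is regular at scale $\delta$ with constants independent of $\nu$, $t$ and $V$, and hence also at the smaller scale $V^{-1/(n-d)}$. \qed

\vskip1ex
\noindent\textbf{Proof of Theorem \ref{thm:polygon}.} We keep the above construction, with $d=1$, $V=L$ and $S$ any embedded circle. Constants may now depend on $M$. Let $c_0$ be a unit speed parametrization of $\Sigma_0$, whose length is at most $C\delta^{1-n}$, and let $c_s=\varphi_s\circ c_0$. The speed of $c_s$ lies between $1/C$ and $C$, and its covariant acceleration is at most $C/\delta$.

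For a small $\theta>0$, divide the parameter circle into equal intervals of length between $\theta\delta/2$ and $\theta\delta$. On each interval, replace $c_s$ by the constant speed minimizing geodesic with the same endpoints. This defines a closed polygon $\tilde c_s$, whose varifold $\tilde\mu_s$ depends continuously on $s$. At equal parameter values, $c_s$ and $\tilde c_s$ are within $C\theta^2\delta$ of each other, and their velocities differ by at most $C\theta$ after parallel transport.

For $\theta$ small enough, independently of $s$ and $\delta$, the polygon is simple. Indeed, on parameter intervals of length a small fixed multiple of $\delta$, its velocity stays in a narrow cone in a chart, so it is injective there. Points of $c_s$ whose parameters are further apart are at distance at least $\delta/C$ by regularity, and this exceeds twice the displacement $C\theta^2\delta$.

The set of parameters at which $c_s$ lies in $Q_i$ has measure at most $C\delta$. On this set, the integrands that define $(\mu_{\Sigma_s}\vert\omega)$ and $(\tilde\mu_s\vert\omega)$ differ by at most $C(\theta^2\delta t+\theta)\Theta_i(\omega)\le C\theta\,\Theta_i(\omega)$. By \eqref{eq:MZ1},
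\[
\big|(\tilde\mu_s\vert\omega)-(\mu_{\Sigma_s}\vert\omega)\big|\le C\theta\,\delta\sum_i\Theta_i(\omega)\le\frac{C\theta\,C_0}{\Lambda}\,\|\omega\|_b .
\]
Fix $\theta$ so small that the last coefficient is at most $1/4$. By \eqref{eq:eighth}, the family $\tilde\mu_s$ satisfies \eqref{eq:close} with the same functions $m_a(s)$ as before. Proposition \ref{prop:absorption} gives a polygon of length $L$ that is a $(t,r)$-design for $\nu$. Its number of edges is at most $C\delta^{-n}\le CL^{n/(n-1)}$. \qed

\section{Proof of Theorem \ref{thm:lower}}
\label{app:lower}
Let $\lambda$ be the normalized length or volume measure of the design, viewed as a probability measure on $X$. The projection of $\nu$ to $X$ has the form $\rho\,\sigma$ with $0\le\rho\le\kappa$, so $\int\rho^2\,d\sigma\le\kappa$. By assumption, $\lambda$ and $\rho\,\sigma$ agree on $\Pi_t$. We first show that the support of $\lambda$ cannot be covered by fewer than a constant times $t^n$ balls of radius $1/t$.

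Let $h_u(x,y)$ be the heat kernel with respect to $\sigma$. By the estimates of Li and Yau \cite{LY}, there is $A\geq1$ such that for $0<u\le1$,
\begin{equation}\label{eq:gauss}
A^{-1}u^{-n/2}e^{-A\dist(x,y)^2/u}\le h_u(x,y)\le A\,u^{-n/2}e^{-\dist(x,y)^2/(Au)} .
\end{equation}
Let $(P_k)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_k$, and set
\[
\mathcal H(u)=\iint h_u\,d\lambda\,d\lambda=\sum_ke^{-u\lambda_k}\Big(\int P_k\,d\lambda\Big)^2 .
\]
Fix $q\geq A^2$ so large that $A^2q^{n/2}e^{1-q}\le1/2$, and let $t\geq\sqrt q$. The terms with $\lambda_k\le t^2$ add up to at most $\int\rho^2\,d\sigma$. Estimating the other terms separately, we find
\[
\mathcal H(q/t^2)\le\kappa+e^{1-q}\,\mathcal H(1/t^2).
\]
On the other hand, \eqref{eq:gauss} gives $h_{1/t^2}\le A^2q^{n/2}h_{q/t^2}$. Hence $\mathcal H(q/t^2)\le2\kappa$.

Suppose that the support of $\lambda$ is covered by $N$ closed balls of radius $1/t$. It is then partitioned into $N$ Borel sets $Y_l$ of diameter at most $2/t$. The lower bound in \eqref{eq:gauss} and the Cauchy--Schwarz inequality give
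\[
2\kappa\geq\mathcal H(q/t^2)\geq c_1t^n\sum_l\lambda(Y_l)^2\geq\frac{c_1t^n}{N}
\]
for some $c_1>0$. Thus $N\geq c_1t^n/(2\kappa)$.

A closed curve of length $L$ is covered by at most $tL+1$ such balls. This proves the first assertion for large $t$.

For the second, embed $X$ isometrically in a Euclidean space. The mean curvature of $\Sigma$ in that space is at most $H_0t+C$, and the Euclidean distance on $X$ is comparable to $\dist$. The monotonicity formula \cite[\S17]{Simon} states that, if the mean curvature is bounded by $H$, then $e^{Hv}v^{-d}$ times the volume of $\Sigma$ in the Euclidean ball of radius $v$ about a point of $\Sigma$ is nondecreasing in $v$. Its limit as $v\to0$ is the volume of $B_1^d$. It follows that $\vol(\Sigma\cap B(x,1/(2t)))\geq c_2t^{-d}$ for all $x\in\Sigma$, with $c_2>0$ depending on $X$, $d$ and $H_0$.

A maximal $1/t$-separated subset of $\Sigma$ has at least $c_1t^n/(2\kappa)$ points, and the open balls of radius $1/(2t)$ centred at these points are disjoint. Therefore $\vol(\Sigma)\geq c_1c_2t^{n-d}/(2\kappa)$. \qed
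\end{appendices}

\end{document}
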